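# Determining the Book Crossing Numbers of $K_n$ via Partial Sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** The vertices of the complete graph $K_n$ lie on the spine of a book with $k$ pages, and each edge must be drawn on one page. How few crossings can there be? A construction going back to Blažek and Koman (1964) has been conjectured to be optimal. This was known for two pages, for $n\le 3k$, and for a few small cases. We prove the conjecture for all $n$ and $k$. The proof treats the problem as a maximum cut, rewrites the resulting quadratic form in partial sums, and completes squares using terms that take the same value on every page. We also obtain an asymptotically sharp crossing lemma for books, and the asymptotic number of pages needed if no edge may be crossed more than $L$ times.

## 1 Introduction and Main Result

In a book drawing of a graph, the vertices lie on a line, and each edge is drawn in one of $k$ half-planes bounded by that line. Equivalently, the vertices form a regular polygon, each edge is a chord with one of $k$ colors, and only crossings between chords of the same color count. How should the chords of $K_n$ be colored? If $k\ge n/2$, they can be split into zigzag paths, with no crossings at all. With fewer colors, it is natural to thicken the zigzags, giving each color to a range of consecutive slopes. We show that this is always optimal.

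One might hope to prove this by showing that a thick zigzag has the fewest crossings among all pages with the same number of chords. That is false, since short chords are much cheaper (Example 2). The zigzag wins only because the long chords must also be placed somewhere. We therefore give each chord a weight depending on its length, and prove a sharp inequality between the weight of a page and its number of crossings.

To state the result, label the vertices of the polygon $1,\dots,n$ clockwise. A *chord* is any pair of vertices, including a side of the polygon. Two chords *cross* if they have four distinct endpoints that alternate around the polygon. A *page* is a set $G$ of chords, and $\mathsf{cr}(G)$ is its number of crossing pairs. The *$k$-page crossing number* $\nu_k(H)$ of an $n$-vertex graph $H$ is the minimum of $\sum_i \mathsf{cr}(G_i)$, over all placements of its vertices on the polygon and all partitions of its edges into pages $G_1,\dots,G_k$. Clearly $\nu_1(K_n)=\binom n4$. We assume throughout that $n\ge4$.

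The *direction* of the chord $ab$ is $a+b \bmod n$. Split the $n$ directions into $k$ blocks of consecutive residues, each of size $\lfloor n/k\rfloor$ or $\lceil n/k\rceil$, and give each block its own page. We call this a *zigzag drawing*. As shown in Proposition 1, its number of crossings is

$$
Z_k(n)\stackrel{\rm def}{=}\frac12\sum_{d=2}^{\lfloor n/k\rfloor}(d-1)(n-1-d)(n-kd). \tag{1}
$$

**Theorem 1 (zigzag drawings are optimal).** *For all $n\ge4$ and $k\ge2$,*

$$
\nu_k(K_n)=Z_k(n).
$$

*In particular, for fixed $k$, $\ \nu_k(K_n)\big/\binom n4\to(2k-1)/k^3$ as $n\to\infty$.*

The appendix converts (1) to the closed form used in the literature and computes the limit.

### 1.1 Related Work

Blažek and Koman [5] introduced the two-page zigzag drawing and indicated its extension to more pages. The general construction was studied by Damiani, D'Antona and Salemi [8], and a variant by Shahrokhi, Sýkora, Székely and Vrťo [13]. De Klerk, Pasechnik and Salazar [10] gave its exact number of crossings and conjectured the statement of Theorem 1.

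The crossing-free range $n\le2k$ is due to Bernhart and Kainen [4]. Ábrego, Aichholzer, Fernández-Merchant, Ramos and Salazar [1] proved the case $k=2$, which is the Harary–Hill conjecture restricted to two-page drawings. Ábrego, Dandurand, Fernández-Merchant, Lagoda and Sapozhnikov [2] settled the range $2k<n\le3k$, and several small cases were verified by computer in [10]. The general lower bounds of [2, 10, 13] leave a constant-factor gap. To our knowledge, no fixed $k\ge3$ had been settled, even asymptotically. A recent preprint [12] announces a proof of the full Harary–Hill conjecture. That conjecture concerns drawings in the plane, so it does not cover books with three or more pages.

The connection between book drawings and maximum cuts is due to Buchheim and Zheng [6]. It was combined with numerical semidefinite programming in [9, 10].

Our method comes from the work of Burin and Shayevitz [7] on guessing with an unreliable oracle. They bound a maximum cut by adding a diagonal to its quadratic form, a classical device [11] that costs nothing on Boolean vectors. They then change variables to the partial sums of the partition vector, in which the form is visibly nonnegative. This shows that an alternating partition is nearly optimal. We follow that plan, but replace the diagonal with a larger family of expressions that are constant on Boolean vectors (Lemma 2 and Remark 1). This makes the bound exact.

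The row and column counts that serve as our partial sums also appear in [1], where their sum is used to identify the $j$-edges of a two-page drawing. The proofs below do not rely on any of the cited results.

### 1.2 Organization

Section 2 counts the crossings of zigzag drawings. Section 3 proves the matching lower bound. Section 4 applies the method to general graphs and to drawings with few crossings per edge.

## 2 Zigzag Drawings

Let $(e,f)$ be an ordered pair of crossing chords. Their endpoints can be listed clockwise as $a,\ a+i,\ b,\ b+j$, where $e=ab$ and $i,j\ge1$ are arc lengths. Call $d=i+j$ the *shift* from $e$ to $f$. Then $2\le d\le n-2$, and $d$ is congruent modulo $n$ to the direction of $f$ minus the direction of $e$. Put

$$
\mu_d\stackrel{\rm def}{=}\tfrac12(d-1)(n-1-d).
$$

**Lemma 1.** *For $2\le d\le n-2$, exactly $n\mu_d$ ordered pairs of crossing chords have shift $d$.*

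*Proof.* There are $n$ choices for $a$ and $d-1$ choices for $(i,j)$. The other two arcs have positive lengths adding up to $n-d$, which gives $n-1-d$ choices. Each pair $(e,f)$ arises twice, since either endpoint of $e$ can serve as $a$. ∎

**Proposition 1.** *For $k\ge2$, every zigzag drawing has exactly $Z_k(n)$ crossings.*

*Proof.* Let $r=\lfloor n/k\rfloor$, so $r\le n-2$. For $2\le d\le r$, let $C(\theta,d)$ be the number of crossings between chords of direction $\theta$ and chords of direction $\theta+d$. Let $\Theta_d$ be the set of directions that remain after deleting the last $d$ from each block, so $|\Theta_d|=n-kd$. Each block has at most $r+1$ directions, and chords with equal or consecutive directions do not cross. The drawing therefore has

$$
\sum_{d=2}^r\ \sum_{\theta\in\Theta_d}C(\theta,d)
$$

crossings. By Lemma 1, the mean of $C(\theta,d)$ over all $\theta$ is $\mu_d$. It suffices to show that its mean over $\Theta_d$ is the same whenever $\Theta_d$ is nonempty.

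Rotating and reflecting the polygon give

$$
C(\theta+2,d)=C(\theta,d),\qquad C(-\theta-d,d)=C(\theta,d).
$$

If $n$ is odd, the first identity shows that $C(\cdot,d)$ is constant. If $n$ is even, it shows that $C(\theta,d)$ depends only on the parity of $\theta$. For odd $d$, the second identity then equates the two parities. For even $d$, the set $\Theta_d$ has equally many even and odd members, because each deleted run does. ∎

**Example 1.** If $n\le 2k$, each block has at most two directions and $Z_k(n)=0$. For $k=3$ and $n=7,\dots,12$, formula (1) gives $2,5,9,20,34,51$.

## 3 Arbitrary Drawings

We now turn to the lower bound. The next example shows why chords of different lengths need different weights.

**Example 2.** Let $n=4h$, and let $G$ consist of the chords that cut off an arc of length at most $h$. This is asymptotically half of all chords, and

$$
\mathsf{cr}(G)=n\sum_{g=1}^{h}(h-g)^2\sim n^4/192.
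$$

A page of the two-page zigzag drawing has asymptotically as many chords, but about $n^4/128$ crossings.

### 3.1 Max-Cut Formulation

Let $\mathcal C_n$ be the graph whose vertices are the chords, with two chords adjacent when they cross. It has $\binom n4$ edges, so $\binom n4-\nu_k(K_n)$ is the size of its maximum $k$-cut. The number of uncut edges inside one part is a quadratic form in the indicator vector of that part. We express this form in partial sums.

Fix a page $G$. For **every** pair $1\le a<b\le n$, whether or not it belongs to $G$, let $x_{ab}=\mathbb 1(ab\in G)$ and define

$$
\ell_{ab}=b-a-1,\qquad p_{ab}=\sum_{c>b}x_{ac},\qquad q_{ab}=\sum_{c<a}x_{cb}.
$$

We view the pairs as the cells of a triangular matrix, with $ab$ in row $a$ and column $b$. Note that

$$
0\le p_{ab}\le n-b,\qquad 0\le q_{ab}\le a-1. \tag{2}
$$

**Proposition 2.** *For every page $G$,*

$$
\mathsf{cr}(G)=\sum_{a<b}p_{ab}\,q_{ab}.
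$$

*Proof.* Four vertices $u<a<b<v$ determine exactly one pair of crossing chords, namely $ub$ and $av$. Hence $\mathsf{cr}(G)=\sum_{u<a<b<v}x_{ub}x_{av}$. Sum over $u$ and $v$ first. ∎

### 3.2 Properties of the Partial Sums

After a simple correction, the multiset of partial sums in a row or column does not depend on the page.

**Lemma 2 (Invariance).** *Fix an integer $r$, and put*

$$
s_{ab}=r-(1-x_{ab})\,\ell_{ab}. \tag{3}
$$

*For every function $f:\mathbb Z\to\mathbb R$,*

$$
\sum_{b:\,b>a}f(s_{ab}-p_{ab})=\sum_{b:\,b>a}f(r-\ell_{ab})\qquad\text{for each row }a,
$$

$$
\sum_{a:\,a<b}f(s_{ab}-q_{ab})=\sum_{a:\,a<b}f(r-\ell_{ab})\qquad\text{for each column }b.
$$

*Proof.* Along row $a$, the numbers $\ell_{ab}$ are $0,1,\dots,n-a-1$. We show that the numbers

$$
\pi_b=p_{ab}+(1-x_{ab})\,\ell_{ab}
$$

are a permutation of these. This suffices, since $s_{ab}-p_{ab}=r-\pi_b$.

Suppose the row contains $\alpha$ ones. At a one, $\pi_b$ is the number of ones to its right. These cells give the values $0,\dots,\alpha-1$. At a zero, $\pi_b$ counts the ones to its right together with all cells to its left. This equals $\alpha$ plus the number of zeros to its left, so these cells give the values $\alpha,\dots,n-a-1$.

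The claim for columns follows by reversing the order of the vertices. ∎

**Remark 1.** If the $x_{ab}$ are treated as real variables, expanding gives

$$
\sum_b\pi_b^2=\sum_b\ell_{ab}^2+\sum_b\ell_{ab}(\ell_{ab}+1)\,(x_{ab}^2-x_{ab}).
$$

Using Lemma 2 with a quadratic $f$ therefore amounts to adding a diagonal to the quadratic form, as in [7]. We will use truncated quadratics.

For an integer $s$, let $T(s)=\binom s2$ if $s\ge0$, and $T(s)=0$ otherwise. Thus $T(s)$ counts the pairs of positive integers $(i,j)$ with $i+j\le s$. For integers $u,v\ge0$, define

$$
R_s(u,v)=\big|\{(i,j):1\le i\le u,\ 1\le j\le v,\ i+j\le s\}\big|.
$$

**Lemma 3 (Rectangles).** *We have $0\le R_s(u,v)\le uv$, and*

$$
R_s(u,v)=T(s)-T(s-u)-T(s-v)+T(s-u-v). \tag{4}
$$

*Proof.* The bounds follow from the definition. Of the $T(s)$ positive pairs with $i+j\le s$, exactly $T(s-u)$ have $i>u$, exactly $T(s-v)$ have $j>v$, and exactly $T(s-u-v)$ have both properties. ∎

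### 3.3 A Weak Bound via Completing the Square

These lemmas already give a bound for every graph.

**Theorem 2.** *Let $H$ have $n$ vertices and $m$ edges. For all integers $k,r\ge1$,*

$$
\nu_k(H)\ge m\binom r2-(k+1)\,n\binom{r+1}3.
$$

*Proof.* By Lemma 3, in each cell of a page $G$,

$$
pq\ge T(s)-T(s-p)-T(s-q), \tag{5}
$$

where we omit the subscripts $ab$. Put

$$
S=\sum_{a<b}T(r-\ell_{ab})\le n\sum_{\ell\ge0}T(r-\ell)=n\binom{r+1}3.
$$

Sum (5) over all cells. By Lemma 2, each of the two subtracted terms sums to $S$. By (3), the first term sums to $S+\sum_{ab\in G}\big(T(r)-T(r-\ell_{ab})\big)$. Proposition 2 now gives

$$
\mathsf{cr}(G)\ge |G|\binom r2-\sum_{ab\in G}T(r-\ell_{ab})-S.
$$

Add this over the $k$ pages. The pages are disjoint, so the middle sums total at most $S$. ∎

When $p,q\le s$, the gap in (5) is $\frac12(s-p-q)(s-p-q-1)$, so this step completes a square over the integers. For $H=K_n$ and $r=\lfloor n/k\rfloor$, Theorem 2 gives asymptotically a fraction $(2k-4)/(2k-1)$ of $Z_k(n)$. We have not yet used the upper bounds in (2). Using them removes the entire loss.

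### 3.4 Proof of Theorem 1 (main result)

If a chord $e$ has $\ell$ vertices on one side and $\ell'=n-2-\ell$ on the other, define its *weight* by

$$
w_r(e)\stackrel{\rm def}{=}R_r(\ell,\ell').
$$

The chords crossing $e$ correspond to the pairs $(i,j)$ of Section 2 with $1\le i\le\ell$ and $1\le j\le\ell'$. Thus $w_r(e)$ counts the chords of $K_n$ that cross $e$ with shift at most $r$ from $e$. By Lemma 1, for $r\le n-2$,

$$
\sum_{\text{all chords }e}w_r(e)=n\sum_{d=2}^r\mu_d. \tag{6}
$$

**Theorem 3 (weighted crossing inequality).** *For every page $G$ and every integer $2\le r\le n-2$,*

$$
\mathsf{cr}(G)\ \ge\ \sum_{e\in G}w_r(e)-\sum_{d=2}^r d\,\mu_d .
$$

*Proof.* Consider a cell $ab$, and again omit its subscripts. Put $P=n-b$ and $Q=a-1$, so that $P+Q=\ell'$. By (2), we may define

$$
\Lambda_{ab}(G)=R_s(p,q)-R_{s-p-q}(P-p,\;Q-q).
$$

Lemma 3 gives $\Lambda_{ab}(G)\le pq$. Hence, by Proposition 2,

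$$
\mathsf{cr}(G)\ge\Lambda(G)\stackrel{\rm def}{=}\sum_{a<b}\Lambda_{ab}(G). \tag{7}
$$

We compute $\Lambda(G)$ exactly. When both terms of $\Lambda_{ab}(G)$ are expanded by (4), the terms $T(s-p-q)$ cancel, leaving

$$
\begin{aligned}
\Lambda_{ab}(G)={}&\big[T(s)-T(s-\ell')\big]\\
&-\big[T(s-p)-T(s-p-Q)\big]\\
&-\big[T(s-q)-T(s-q-P)\big].
\end{aligned}
$$

The number $Q$ is constant along each row. Lemma 2, applied with $f(z)=T(z)-T(z-Q)$, shows that the sum of the second bracket over a row does not depend on $G$. Likewise $P$ is constant along each column, so the sum of the third bracket over a column does not depend on $G$.

The first bracket depends on $G$ only through $x_{ab}$. As $x_{ab}$ changes from $0$ to $1$, the value of $s$ changes from $r-\ell$ to $r$. The bracket then increases by

$$
T(r)-T(r-\ell')-T(r-\ell)+T(r-\ell-\ell')=w_r(ab),
$$

by (4). Therefore

$$
\Lambda(G)=\Lambda(\emptyset)+\sum_{e\in G}w_r(e). \tag{8}
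$$

For the empty page, $p=q=0$ and $s=r-\ell$, so $-\Lambda_{ab}(\emptyset)=R_{r-\ell}(P,Q)$. This counts the quadruples

$$
1\le a-j<a<b<b+i\le n
$$

whose span $(b+i)-(a-j)=i+j+\ell+1$ is at most $r+1$. Summing over the cells, $-\Lambda(\emptyset)$ is the number of four-element subsets of $\{1,\dots,n\}$ with span at most $r+1$. The number with span exactly $d+1$ is

$$
(n-1-d)\binom d2=d\,\mu_d .
$$

Thus $\Lambda(\emptyset)=-\sum_{d=2}^r d\mu_d$, and the theorem follows from (7) and (8). ∎

Now let $k\ge2$ and $r=\lfloor n/k\rfloor$. If $r\le1$, then $Z_k(n)=0$ and the lower bound is trivial. Otherwise $2\le r\le n-2$. Apply Theorem 3 to each page of an arbitrary $k$-page drawing of $K_n$. Every chord lies on exactly one page, so (6) gives

$$
\sum_{i=1}^k\mathsf{cr}(G_i)\ \ge\ n\sum_{d=2}^r\mu_d-k\sum_{d=2}^r d\,\mu_d\ =\ \sum_{d=2}^r(n-kd)\,\mu_d\ =\ Z_k(n).
$$

Together with Proposition 1, this proves Theorem 1. ∎

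## 4 Additional Results

### 4.1 A Crossing Lemma for Books

Shahrokhi et al. [13] proved a lower bound on $\nu_k(H)$ with leading term $m^3/(37k^2n^2)$. Theorem 2 yields the best possible constant as $k$ grows.

**Corollary 1.** *If $H$ has $n$ vertices and $m\ge(k+1)n$ edges, then*

$$
\nu_k(H)\ge\frac23\cdot\frac{\big(m-(k+1)n\big)^3}{(k+1)^2n^2}.
$$

*No constant larger than $2/3$ is valid for all $k$ and $H$.*

*Proof.* Put $N=(k+1)n$, $\rho=2m/N\ge2$ and $r=\lfloor\rho\rfloor$. Since $r\binom r2-2\binom{r+1}3=\binom r3$, Theorem 2 gives

$$
\nu_k(H)\ge\frac N2\left[\binom r3+(\rho-r)\binom r2\right].
$$

The bracket is the linear interpolation, between $r$ and $r+1$, of the function $\rho(\rho-1)(\rho-2)/6$. This function is convex for $\rho\ge1$. Hence $\nu_k(H)\ge N(\rho-2)^3/12$, which is the stated bound.

For sharpness, take any $k,r\ge2$ and an odd $n\ge kr$. Let $H$ consist of $k$ disjoint blocks of $r$ consecutive directions, so that $m=kr(n-1)/2$. Give each block its own page. Since $C(\theta,d)=\mu_d$ for odd $n$, the number of crossings is

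$$
k\sum_{d=2}^{r}(r-d)\mu_d\le k\,\frac{n-1}2\binom r3\le\frac23\cdot\frac{m^3}{k^2(n-1)^2}.
$$

The ratio of the right side to the lower bound tends to $1$ as $k,r\to\infty$. ∎

### 4.2 Few Crossings per Edge

Let $\tau_L(n)$ be the least number of pages on which $K_n$ can be drawn so that each edge is crossed at most $L$ times. Aichholzer et al. [3] studied this quantity in the language of edge partitions of convex geometric graphs. They proved the upper bound below, which is roughly $n/\sqrt{2L}$, and a lower bound of $(n-1)/(4.93\sqrt L)$. We show that their upper bound is asymptotically correct.

**Theorem 4.** *If $r\ge2$ and $L=\binom{r-1}2$, then*

$$
\frac nr-2<\tau_L(n)\le\left\lceil\frac nr\right\rceil .
$$

*For general $L$, we have $\tau_L(n)\sim n/\sqrt{2L}$ whenever $L\to\infty$ and $L=o(n^2)$.*

*Proof.* For the upper bound, use blocks of at most $r$ consecutive directions. Suppose the direction of a chord has $u$ predecessors and $v$ successors in its block. Counting by shifts, the chord is crossed at most $T(u)+T(v)\le T(r-1)=L$ times.

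For the lower bound, we may assume $n\ge2r$. Put $t=r-1$, and delete from the drawing every chord with $\ell_{ab}<t$. This leaves $\binom{n-r+1}2$ chords. Let $G$ be one of the resulting pages, and define $s_{ab}$ by (3) with $t$ in place of $r$. Write $z_+=\max\{z,0\}$. In each cell,

$$
q\,\mathbb 1(p>0)+s_+\mathbb 1(p=0)\ \ge\ \min\{q,s_+\}\ =\ s_+-(s-q)_+ . \tag{9}
$$

We first sum the right side over all cells. Since $(t-\ell)_+=0$ on $G$, we have $\sum s_+=t|G|+\sum(t-\ell)_+$. By Lemma 2, $\sum(s-q)_+=\sum(t-\ell)_+$. The right side of (9) therefore sums to $t|G|$.

Next we show that the left side sums to at most $\binom{t+1}2$ in each row $a$. If the row contains no chord of $G$, then $p=0$ throughout, and the sum is at most $\sum_{\ell\ge0}(t-\ell)_+=\binom{t+1}2$. Otherwise, let $c$ be maximal with $ac\in G$.

- The cells with $b<c$ contribute $\sum_{a<b<c}q_{ab}$. This counts distinct chords of $G$ that cross $ac$, so it is at most $L=\binom t2$.
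- The cell $ac$ contributes $t$.
- The cells with $b>c$ have $p=0$ and $s<0$, so they contribute nothing.

The total is again at most $\binom{t+1}2$.

There are $n-1$ rows, so $t|G|\le(n-1)\binom{t+1}2$, that is, $|G|\le(n-1)r/2$. The number of pages is therefore at least

$$
\frac{(n-r+1)(n-r)}{(n-1)\,r}=\frac{n-2r+2}{r}+\frac{(r-1)(r-2)}{(n-1)\,r}>\frac nr-2 .
$$

For general $L$, choose $r$ with $\binom{r-1}2\le L<\binom r2$. Since $\tau_L(n)$ is non-increasing in $L$, we get $n/(r+1)-2<\tau_L(n)\le\lceil n/r\rceil$. The last claim follows because $r=\sqrt{2L}+O(1)$. ∎

## 5 Discussion

We have determined $\nu_k(K_n)$ for all $n$ and $k$, and with it the maximum $k$-cut of $\mathcal C_n$. The lower bound rests on Lemma 2, which makes the nonlinear cell bounds $\Lambda_{ab}$ add up to an affine function of the page.

Several questions remain. We have not classified the optimal drawings. The proof shows that when $n\ge2k$, a drawing is optimal exactly when $\Lambda_{ab}=p_{ab}q_{ab}$ in every cell of every page, which may serve as a starting point. Theorem 4 leaves a gap of at most two pages when $L$ is a triangular number, and a larger gap otherwise. Finally, Theorem 3 applies to the pages of any graph, but the weights then depend on the order of the vertices. We do not obtain exact values for other families, such as complete bipartite graphs.

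## Appendix

Let $r=\lfloor n/k\rfloor$ and $z=n-kr$. The conjectured value is usually written as

$$
z\,F(r+1,n)+(k-z)\,F(r,n),\qquad F(h,n)=\frac{h(h-1)(h-2)(2n-3-h)}{24}. \tag{10}
$$

To see that this equals (1), write $\mu_d=\frac{n-3}2(d-1)-\binom{d-1}2$. Then

$$
\sum_{d=2}^{h}(h-d)\,\mu_d=\frac{n-3}2\binom h3-\binom h4=F(h,n).
$$

Add this identity over $z$ blocks of size $r+1$ and $k-z$ blocks of size $r$. The coefficient of $\mu_d$ becomes $n-kd$ for $2\le d\le r$, and zero for $d>r$. This is (1).

For fixed $k$ and $n\to\infty$, expression (10) is asymptotic to

$$
\frac{k}{24}\left(\frac nk\right)^3\left(2n-\frac nk\right)=\frac{2k-1}{k^3}\cdot\frac{n^4}{24},
$$

which gives the limit in Theorem 1.
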